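\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\renewcommand{\injlim}{\varinjlim}
\setlist[enumerate,1]{label=(\roman*)}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
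\newcommand{\Af}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lis}{\textnormal{lis}}
\newcommand{\tp}{\textnormal{top}}
\newcommand{\et}{\textnormal{ét}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Hilb}{\operatorname{Hilb}^{\textnormal{fr}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SH}{\mathsf{SH}}

\title{The Oka principle for motivic cohomology theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Oka principle predicts that cohomological invariants of Stein compacta and commutative Banach algebras are governed by topology. Aoki confirmed this for étale Chow groups and showed that his description fails without étale descent. We prove that, with finite coefficients, the principle holds for every theory represented by a motivic spectrum: The Gelfand transform induces an equivalence, and the value depends only on the homotopy type of the Gelfand spectrum. The geometric reason is that every smooth affine variety, even a hyperbolic one, satisfies the Oka principle after a morphism that splits in the stable motivic homotopy category.
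\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

All Banach algebras here are complex, commutative, and unital, and \(\Sp(A)\) is the space of characters of~\(A\). Varieties are over~\(\CC\) and may be disconnected; we use the same letter for a variety and its complex points. A \emph{Stein compactum} is a compact subset~\(K\) of a complex manifold with a basis of Stein neighborhoods, and \(\sO(K)\) is the ring of holomorphic germs along~\(K\).

\subsection{Beyond étale descent}

The classical instances of the Oka principle rest on the following; see~\cite[Chapter~5]{For}:

\begin{theorem}[Grauert, Gromov, Forstnerič]\label{oka}
Let \(Y\) be an Oka manifold, e.g., a complex homogeneous space. Every continuous map from a Stein compactum to~\(Y\) is homotopic to a holomorphic map, which is unique up to holomorphic homotopy.
\end{theorem}

Together with its Banach algebra versions~\cite{Nov,Tay}, this treats invariants classified by such a target, such as~\(K_0\). Higher \(K\)-groups with finite coefficients were treated by Fischer and Prasolov~\cite{Fis,Pra}. Building on Benoist's comparison theorem~\cite{Ben}, Aoki recently added a motivic instance~\cite[Theorems~A and~D]{Aok}:

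\begin{theorem}[Aoki]\label{aoki}
For a Banach algebra~\(A\), the étale Chow group \(\CH^q_{\et}(A)\) is \(H^{2q}(\Sp(A);\ZZ)\). Moreover, the étale motivic cohomology of~\(A\) with coefficients in~\(\FF_p\) is the cohomology of~\(\Sp(A)\) with coefficients in~\(\FF_p\).
\end{theorem}

He also showed that the first statement is false for ordinary Chow groups~\cite[Example~5.7]{Aok}. A different extension of motivic cohomology to singular rings repairs it for \(\sC(X)\)~\cite{AokC}, but not for general Banach algebras~\cite[Remark~5.8]{Aok}. There are two possible explanations. Either motivic invariants detect the complex structure, or they are topological but differ from singular cohomology. To make this precise, we extend the lisse motivic cohomology used in~\cite{Aok} to arbitrary theories:

\begin{definition}\label{lisse}
Let \(E\in\SH(\CC)\) be a motivic spectrum. For a smooth variety~\(V\), let \(E(V)\) be the spectrum of maps \(\Sigma^\infty_+V\to E\). We write \(E^{\lis}\) for the left Kan extension of \(B\mapsto E(\Spec B)\) from smooth \(\CC\)-algebras to all commutative \(\CC\)-algebras.
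\end{definition}

On a filtered colimit of smooth algebras, such as \(\sO(K)\), this is the usual value of the theory. Since \(A^\times\) is one of the resulting invariants, we can expect a topological answer in all degrees only with finite coefficients.

\begin{question}\label{question}
For which~\(E\) is \(E^{\lis}(A)/m\) determined by the topology of~\(\Sp(A)\)?
\end{question}

We prove that no condition on~\(E\) is needed:

\begin{Theorem}\label{main}
Let \(A\) be a Banach algebra, \(E\) a motivic spectrum, and \(m\geq1\). The Gelfand transform induces an equivalence
\[
E^{\lis}(A)/m\simeq E^{\lis}(\sC(\Sp(A)))/m.
\]
More precisely, for every \(i\in\ZZ\) there is a natural isomorphism
\[
\pi_i(E^{\lis}(A)/m)\simeq\injlim_{\Sp(A)\to V}\pi_i(E(V)/m),
\]
where the colimit runs over smooth affine varieties~\(V\) equipped with a homotopy class of continuous maps from~\(\Sp(A)\).
\end{Theorem}

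In particular, the fiber of \(E^{\lis}(A)\to E^{\lis}(\sC(\Sp(A)))\) is always rational. The same formula holds for \(\sO(K)\), and we obtain the following:

\begin{corollary}\label{list}
For a semianalytic Stein compactum~\(K\), the following invariants of the regular ring~\(\sO(K)\) depend only on the homotopy type of~\(K\) and are functorial for continuous maps:
\begin{enumerate}
\item motivic cohomology with finite coefficients, in all bidegrees;
\item the same for \(Y\times\Spec\sO(K)\), where \(Y\) is any fixed smooth variety;
\item the Bloch--Ogus groups with finite coefficients, including unramified cohomology;
\item the coniveau filtration on \(H^*(K;\ZZ/m)\);
\item the Witt groups.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem~\ref{main} reduces these invariants to homotopy functors of~\(\Sp(A)\), but we do not compute those functors in closed form. We also do not treat noncompact Stein spaces, for which the étale case is in~\cite{Ben2}.
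\end{remark}

\subsection{Outline}

We recall framed correspondences in Section~\ref{s:framed}. We call a morphism \(\iota\colon V\to V'\) \emph{split} if some framed correspondence \(V'\to V\) retracts it up to a constant; see Definition~\ref{split}. Then \(\Sigma^\infty_+\iota\) has a retraction. The main input, proved in Section~\ref{s:oka}, is a version of Theorem~\ref{oka} for an arbitrary target. It needs no finite coefficients:

\begin{Theorem}\label{main-oka}
Let \(K\) be a Stein compactum and \(V\) a smooth affine variety.
\begin{enumerate}
\item For every continuous map \(f\colon K\to V\), there is a split morphism \(\iota\colon V\to V'\) such that \(\iota f\) is homotopic to a holomorphic map.
\item For homotopic holomorphic maps \(g_0\), \(g_1\colon K\to V\), there is a split morphism \(\iota\colon V\to V'\) such that \(\iota g_0\) and \(\iota g_1\) are holomorphically homotopic.
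\end{enumerate}
\end{Theorem}

The model case is that of a curve, which maps to its generalized Jacobian. In general, we first fix an approximation problem on a convex set and then choose a family of curves in~\(V\) adapted to it. The variety~\(V'\) parametrizes framed divisors on these curves. The exponential maps of their Jacobians, which we write using Baker--Akhiezer functions~\cite{Kri}, supply the entire maps that solve the problem. We set this up in Section~\ref{s:curves}.

Finite coefficients enter through the following, proved in Section~\ref{s:rigid}:

\begin{Theorem}\label{main-rig}
Let \(K\) be a Stein compactum and \(V\) a smooth affine variety. If \(a\), \(b\colon K\to V\) are holomorphically homotopic, then \(a-b\) is divisible by every positive integer in the group of stable motivic maps from \(\Spec\sO(K)\) to~\(V\).
\end{Theorem}

This is a form of Suslin rigidity~\cite{Sus}, and we do not claim novelty for its method. The framed version for henselian local rings is due to Ananyevskiy--Druzhinin~\cite{AD}, and Druzhinin~\cite{Dru} treated smooth affine henselian pairs. We include a proof because Section~\ref{s:curves} makes it short.

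We deduce Theorem~\ref{main} in Section~\ref{s:comparison} and discuss Corollary~\ref{list} in Section~\ref{s:cycles}.

\subsection*{Convention}

A holomorphic map on a compact set is a germ along it. A \emph{holomorphic homotopy} is a continuous path of holomorphic maps on a fixed neighborhood.

A closed submanifold of~\(\CC^N\) is a holomorphic retract of a neighborhood. We use this in two ways. First, sufficiently close maps to a smooth affine variety are joined by a homotopy that is holomorphic in time as well. Second, by embedding a Stein neighborhood of~\(K\) and taking the hull, Theorems~\ref{main-oka} and~\ref{main-rig} reduce to the case of a polynomially convex set \(K\subset\CC^N\).

\section{Recollection: framed correspondences}\label{s:framed}

\subsection{Split morphisms}

A \emph{framed correspondence} from~\(S\) to~\(V\) consists of a finite syntomic morphism \(Z\to S\), a morphism \(Z\to V\), and a trivialization of the cotangent complex of \(Z\to S\) in the \(K\)-theory space of~\(Z\). The notion originates with Voevodsky; see~\cite{GP}. For smooth affine \(S\) and~\(V\), we write \(\Fr(S,V)\) for the set of these modulo \(\Af^1\)-homotopy. We use the following from~\cite[Sections~2.3, 3, and~5.1]{EHKSY}:

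\begin{theorem}[Elmanto--Hoyois--Khan--Sosnilo--Yakerson]\label{ehksy}
\leavevmode
\begin{enumerate}
\item The sets \(\Fr(S,V)\) form a semiadditive category, with sum given by disjoint union. The functor \(\Sigma^\infty_+\) extends to an additive functor from it to the homotopy category of~\(\SH(\CC)\).
\item Let \(\Hilb_N(V)\) parametrize finite local complete intersections \(Z\subset\Af^N\) with a basis of the conormal module and a map \(Z\to V\). It is a disjoint union of smooth quasiprojective varieties. For smooth affine~\(S\), the set \(\Fr(S,V)\) is the quotient of \(\injlim_N\Hom(S,\Hilb_N(V))\) by chains of \(\Af^1\)-homotopies.
\end{enumerate}
\end{theorem}

\begin{definition}\label{split}
A correspondence is \emph{constant} if it is pulled back from \(\Spec\CC\). A morphism \(\iota\colon V\to V'\) of smooth affine varieties is \emph{split} if there are \(r\in\Fr(V',V)\) and a constant~\(c\) satisfying \(r\iota=\id+c\).
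\end{definition}

Split morphisms are closed under composition. Every correspondence from an affine space is constant.

\begin{example}\label{parallel}
Embed \(V\) in~\(\Af^n\) with \(n\geq1\), and let \(M\) be the total space of the normal bundle. The zero section \(V\to M\) is split. The variety~\(M\) has pure dimension~\(n\) and trivial cotangent bundle.
\end{example}

\begin{lemma}\label{amalgam}
For \(i=0\), \(1\), let \(p_i\colon S\to S_i\) be morphisms of smooth affine varieties and \(z_i\in\Fr(S_i,V)\). Suppose \(z_0p_0=z_1p_1\). Then there are a smooth affine variety~\(U\), a correspondence \(z\in\Fr(U,V)\), and morphisms \(q_i\colon S_i\to U\) such that \(zq_i=z_i\) and the continuous maps \(q_0p_0\) and \(q_1p_1\) are homotopic.
\end{lemma}

\begin{proof}
By Theorem~\ref{ehksy}, for large~\(N\) we can represent~\(z_i\) by morphisms to \(\Hilb_N(V)\) whose restrictions to~\(S\) are joined by a chain of \(\Af^1\)-homotopies. Only finitely many components are involved. Let \(U\) be a Jouanolou torsor over their union. The two morphisms lift to~\(U\) because the~\(S_i\) are affine, and the projection from~\(U\) is a homotopy equivalence.
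\end{proof}

\subsection{Correspondences from equations}

Let \(M\) be a smooth affine variety of pure dimension~\(n\) with a chosen basis of~\(\Omega^1_M\). Let \(S\) be smooth affine, and let \(\tau=(\tau_1,\dotsc,\tau_n)\) and~\(\sigma\) be functions on \(S\times M\times\Af^1\). We write~\(t\) for the last coordinate.

Suppose that \(Z\) is open and closed in the zero scheme of \((\tau,\sigma)\) and finite over~\(S\). Then \(Z\to S\) is syntomic, and its cotangent complex is a map between two free modules with given bases of size~\(n+1\). We obtain a class \([Z,\sigma]\in\Fr(S,M)\), suppressing~\(\tau\) from the notation. It is additive in~\(Z\) and compatible with base change.

\begin{lemma}\label{rules}
In this situation, the following hold:
\begin{enumerate}
\item The class \([Z,\sigma]\) depends only on~\(\sigma\) modulo \((\tau)+I_Z^2\).
\item Suppose that \(Z\) is the graph of \((a,t_0)\), where \(a\colon S\to M\) and \(t_0\in\CC\), and that the differentials of the~\(\tau_i\) in the direction of~\(M\) are the chosen basis along~\(Z\). Then \([Z,t-t_0]=a\).
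\item Let \(u\) be a function invertible along~\(Z\) and \(j\geq1\). Let \(Z_j\) be the part of the zero scheme of \((\tau,u\sigma^j)\) supported on~\(Z\). Then \([Z_j,u\sigma^j]=j[Z,u\sigma]\) in~\(\SH(\CC)\).
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and~(ii), the bases being compared differ by a unipotent triangular matrix, which is \(\Af^1\)-homotopic to the identity.

For~(iii), we add a coordinate~\(z\) and consider the two homotopies
\[
(\tau,\ \sigma-\lambda z,\ uz^j),\qquad(\tau,\ \sigma,\ u(z^j-\lambda)),
\]
taking in each case the zeros lying over~\(Z\). They agree at \(\lambda=0\). At \(\lambda=1\), the first gives \([Z_j,u\sigma^j]\) by eliminating~\(z\), and the second gives \(j\)~copies of \([Z,u\sigma]\). Both identifications hold up to multiplying framings by elements of~\(\CC^\times\). These act trivially in \(\SH(\CC)\), since the endomorphism ring of the motivic sphere is \(\operatorname{GW}(\CC)=\ZZ\)~\cite{Mor}.
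\end{proof}

\subsection{Stable presheaves}

\begin{definition}
A \emph{stable presheaf} is an additive contravariant functor~\(F\) to abelian groups, defined on the objects \(\Sigma^\infty_+V\) of the homotopy category of \(\SH(\CC)\) with \(V\) smooth affine. For a \(\CC\)-algebra~\(R\) and a compact Hausdorff space~\(X\), we set
\[
F(R)=\injlim_{\Spec R\to V}F(V),\qquad F^{\tp}(X)=\injlim_{X\to V}F(V).
\]
The second colimit is taken over homotopy classes of continuous maps.
\end{definition}

If \(\iota\) is split, then \(\iota^*\) is surjective: We have \(\beta=\iota^*r^*\beta-c^*\beta\), and \(c^*\beta\) is pulled back from a point.

For a semianalytic Stein compactum~\(K\), the ring \(\sO(K)\) is noetherian~\cite{Fri} and regular, hence a filtered colimit of smooth algebras by Popescu's theorem. The latter property follows for every Stein compactum by passing to neighborhoods. We write \(\{K,V\}\) for the value on~\(\sO(K)\) of the stable presheaf represented by~\(V\); this is the group in Theorem~\ref{main-rig}. Data of finite presentation over~\(\sO(K)\) descend to a smooth algebra, so Lemma~\ref{rules} applies in \(\{K,M\}\).

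\section{Families of curves}\label{s:curves}

In this section, we fix~\(M\) as in Example~\ref{parallel} together with a basis of~\(\Omega^1_M\). We write~\(R\) for its coordinate ring.

\subsection{Curves finite over a line}

By Noether normalization and the Quillen--Suslin theorem, \(R\) is free over a polynomial subring \(\CC[y_1,\dotsc,y_n]\) with a basis \(v_0=1,v_1,\dotsc,v_l\). Choose \(\mu\geq1\) bounding the degrees of the structure constants. We filter \(R[t]\) by giving \(y_i\) and~\(t\) degree~\(1\), and \(v_1,\dotsc,v_l\) degree~\(\mu\). This filtration is multiplicative, and the associated graded ring is free over \(\CC[y,t]\).

For \(d\geq1\) and \(\epsilon\in\CC^\times\), let \(T=T_{d,\epsilon}\) be the affine space of tuples \(\tau\in R[t]^n\) of the form
\[
\tau_i=\epsilon y_i^d+(\text{terms of degree less than }d).
\]
Let \(C_\tau\subset M\times\Af^1\) be the zero scheme of~\(\tau\). The leading forms are a regular sequence. Hence \(R[t]/(\tau)\) is a filtered free \(\CC[t]\)-module on the monomials \(e_\alpha=y^av_j\) with all \(a_i<d\), and the same is true in families.

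Let \(\mu_\alpha\) be the degree of~\(e_\alpha\) and \(\delta\) the number of these monomials. The algebra \(R[t]/(\tau)\) extends to a sheaf of algebras
\[
\cA_\tau=\bigoplus_\alpha\cO(-\mu_\alpha)
\]
on~\(\PP^1\), with frame \(t^{-\mu_\alpha}e_\alpha\) at infinity. Only its multiplication depends on~\(\tau\).

We call \(\sigma\in R[t]/(\tau)\) \emph{monic of degree~\(k\)} if \(t^{-k}\sigma\) is regular at infinity with value~\(1\), i.e., if its leading form is~\(t^k\). Its zero scheme \(Z(\sigma)\subset C_\tau\) then has a coordinate ring with basis \(t^je_\alpha\), \(0\leq j<k\), also in families. Monic elements of a given degree form an affine space.

\subsection{Baker--Akhiezer functions}

We now regard~\(\cA_\tau\) as an analytic sheaf. Let \(H\) be the span of the elements \(t^{-j}e_\alpha\) with \(1\leq j\leq\mu_\alpha\), and let \(\nu=\dim H\). Note that \(h^1(\cA_\tau)\leq\nu\).

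\begin{definition}
For \(h\in H\) and \(k\in\ZZ\), let \(\cL_h(k)\) be the invertible \(\cA_\tau\)-module that equals~\(\cA_\tau\) over~\(\CC\) and is generated by \(t^k\exp(h)\) over \(\PP^1\setminus\{0\}\). A \emph{Baker--Akhiezer function} of exponent~\(h\) and degree~\(k\) is a section \(s\in\cA_\tau(\CC)\) such that \(t^{-k}\exp(-h)s\) extends over infinity with value~\(1\).
\end{definition}

Exponents and degrees add under multiplication. Those of exponent~\(0\) are the monic elements. The family \(\cL_{\lambda h}\) shows that \(\cL_h\) and~\(\cA_\tau\) have the same degree as vector bundles. Therefore, \(\cA_\tau/(s)\) has length~\(k\delta\), and it forms a holomorphic vector bundle when \(s\) varies.

It is important that the bound in the next statement is independent of \(\tau\) and~\(h\), although the curves may be reducible and nonreduced:

\begin{lemma}\label{vanishing}
We have \(H^1(\PP^1,\cL_h(k))=0\) for \(k>2\nu\).
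\end{lemma}

\begin{proof}
Otherwise, Serre duality gives a nonzero \(\cA_\tau\)-linear map from \(\cL_h(k)\) to \(\omega=\mathcal{H}om_{\cO}(\cA_\tau,\cO(-2))\). Its image has the form \(\mathcal G=\cL_h(k)\otimes_{\cA_\tau}\cA'\), where \(\cA'\) is a nonzero quotient algebra of~\(\cA_\tau\) that is a vector bundle. Deforming~\(h\) to~\(0\), we get
\[
\chi(\mathcal G)=\chi(\cA')+k\operatorname{rank}\cA'\geq k-h^1(\cA_\tau).
\]
On the other hand, \(\chi(\mathcal G)\leq h^0(\omega)=h^1(\cA_\tau)\). Hence \(k\leq2\nu\).
\end{proof}

\begin{lemma}\label{interpolation}
Over a complex manifold, consider holomorphic families of \(\tau\in T\), of \(h\in H\), of quotients~\(Q\) of \(\cA_\tau|_{\CC}\) of constant finite length~\(\ell\), and of elements \(q\in Q\). For \(k\geq2\nu+\ell+2\), the Baker--Akhiezer functions of exponent~\(h\) and degree~\(k\) that map to~\(q\) form a holomorphic affine bundle. For \(h=0\), the same holds for algebraic families.
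\end{lemma}

\begin{proof}
Fiberwise, \(Q\) is killed by a polynomial in~\(t\) of degree~\(\ell\). Hence the kernel of \(\cL_h(k)\to\cL_h(k)|_\infty\oplus Q\) contains \(\cL_h(k-1-\ell)\) with a quotient of finite length. By Lemma~\ref{vanishing} and base change, the spaces \(H^0(\cL_h(k))\) form a vector bundle surjecting onto \(\cL_h(k)|_\infty\oplus Q\). We take the preimage of the section \((1,q)\).
\end{proof}

Let \(\Delta\subset\CC\) be a compact convex neighborhood of \([0,1]\). We say that \(s_0\in\cA_\tau(\Delta)\) is \emph{of type~\(k\)} if \(s_0=t^k\exp(\xi)\) near~\(\partial\Delta\) for some \(\xi\in\cA_\tau(\partial\Delta)\). In families, we require~\(\xi\) to depend holomorphically on the parameters.

\begin{lemma}\label{factor}
If \(s_0\) is of type~\(k\), then \(s_0=\exp(\xi_+)s\), where \(\xi_+\in\cA_\tau(\Delta)\) and \(s\) is a Baker--Akhiezer function of degree~\(k\) without zeros outside~\(\Delta\). The data \(\xi_+\), \(s\), and the exponent of~\(s\) can be chosen holomorphically in families.
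\end{lemma}

\begin{proof}
Apply the Cauchy integral to each coordinate of~\(\xi\). This gives \(\xi=\xi_++\xi_-\), where \(\xi_+\) is holomorphic on~\(\Delta\), and the coordinates of~\(\xi_-\) are holomorphic outside~\(\Delta\) and vanish at infinity. Truncating their expansions at infinity gives \(h\in H\) such that \(\xi_--h\) is a section of~\(\cA_\tau\) vanishing at infinity. We define~\(s\) as \(\exp(-\xi_+)s_0\) on~\(\Delta\) and as \(t^k\exp(\xi_-)\) outside.
\end{proof}

\subsection{Curves following a homotopy}

\begin{lemma}\label{branch}
Let \(K\subset\CC^N\) be polynomially convex and \(\phi\colon K\times[0,1]\to M\) holomorphic. There are \(T=T_{d,\epsilon}\), a set~\(\Delta\) as above, and a morphism \(M\times M\times\Af^N\to T\), \((a,b,x)\mapsto\tau_{a,b,x}\), with the following properties:
\begin{enumerate}
\item The tuple \(\tau_{a,b,x}\) vanishes at \((a,0)\) and \((b,1)\). At these points, its differential in the direction of~\(M\) is the chosen basis.
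\item Let \(x\) be near~\(K\), \(a=\phi(x,0)\), and \(b=\phi(x,1)\). The part of \(C_{\tau_{a,b,x}}\) over~\(\Delta\) has an open and closed subspace that is the graph of a map \(\Delta\to M\) sending \(0\) to~\(a\) and \(1\) to~\(b\). This map is jointly holomorphic in \(x\) and~\(t\).
\end{enumerate}
\end{lemma}

We refer to the graph in~(ii) as the \emph{branch}.

\begin{proof}
Choose~\(\Delta\) so that \(\phi\) is holomorphic on \(K\times\Delta\). Lifting the basis of the conormal module of the diagonal gives a morphism \(\psi\colon M\times M\to\Af^n\) such that \(\psi_a=\psi(a,-)\) vanishes at~\(a\) with the chosen basis as differential. All~\(\psi_a\) lie in a fixed finite-dimensional subspace of~\(R^n\). We can write
\[
\psi_{\phi(x,t)}=(1-t)\psi_{\phi(x,0)}+t\psi_{\phi(x,1)}+t(t-1)\chi^0(x,t),
\]
where \(\chi^0\) is holomorphic on \(K\times\Delta\) with values in that subspace. By Oka--Weil, we approximate~\(\chi^0\) on a neighborhood by a polynomial map~\(\chi\). We define the \(i\)th entry of \(\tau_{a,b,x}\) as
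\[
\bigl((1-t)\psi_a+t\psi_b+t(t-1)\chi(x,t)\bigr)_i+\epsilon\,(y_i-y_i(a))^2(y_i-y_i(b))^2y_i^{d-4},
\]
where \(d\geq4\) exceeds the degree of the first summand. Then (i)~holds.

For a sufficiently good approximation and then sufficiently small~\(\epsilon\), the implicit function theorem gives a unique zero near \(\phi(x,t)\) for each \((x,t)\), and this zero is simple. By uniqueness and~(i), it is~\(a\) at \(t=0\) and~\(b\) at \(t=1\). This proves~(ii).
\end{proof}

We write \(\Gamma_a\) and~\(\Gamma_b\) for the sections \((a,0)\) and \((b,1)\). By~(i), they are open and closed in \(Z(t)\) and \(Z(t-1)\), respectively.

\section{Rigidity}\label{s:rigid}

\begin{proof}[Proof of Theorem~\ref{main-rig}]
We may assume that \(K\) is polynomially convex and that \(V=M\) is as in Section~\ref{s:curves}. After subdividing the homotopy, we may also assume that it is given by a holomorphic map \(\phi\colon K\times[0,1]\to M\). Consider the family \(x\mapsto\tau_{a(x),b(x),x}\) from Lemma~\ref{branch}, and write \(Z(t-1)=\Gamma_b\sqcup D^\flat\). Fix \(m\geq1\).

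Let \(s_0\) be the function over~\(\Delta\) that equals~\(t\) on the branch and \(t-1\) on its complement. It is of type~\(1\), and its zero scheme is \(\Gamma_a\sqcup D^\flat\). Write \(s_0=\exp(\xi_+)s\) as in Lemma~\ref{factor}, and let \(h\) be the exponent of~\(s\).

By Lemma~\ref{interpolation} and Cartan's Theorem~B, there is a family~\(s'\) of Baker--Akhiezer functions of exponent \(-h/m\) and some degree~\(k\) with
\[
s'\equiv\exp(\xi_+/m)\pmod s.
\]
Then \(\sigma=s\,s'^m\) has exponent~\(0\). It is therefore monic of degree \(1+mk\), with coefficients in~\(\sO(K)\). The functions \(s\) and~\(s'\) have no common zero, and \(\sigma\equiv s_0\) modulo~\(s^2\). Thus \(Z(\sigma)=\Gamma_a\sqcup D^\flat\sqcup D'\), where \(D'\) is cut out by~\(s'^m\).

By Weierstrass division, the holomorphic functions on \(Z(\sigma^2)\) along~\(K\) are exactly the algebraic ones over~\(\sO(K)\). Hence this decomposition is algebraic, and \(s\) and~\(s'\) have algebraic representatives modulo~\(\sigma^2\). By Lemma~\ref{rules}, the class \([D',\sigma]\) is divisible by~\(m\) in \(\{K,M\}\), and
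\[
[Z(\sigma),\sigma]\equiv a+[D^\flat,t-1]\pmod m.
\]
On the other hand, linear interpolation joins~\(\sigma\) to \((t-1)^{1+mk}\) through monic elements. Using Lemma~\ref{rules} again, we get
\[
[Z(\sigma),\sigma]=(1+mk)[Z(t-1),t-1]\equiv b+[D^\flat,t-1]\pmod m.
\]
Hence \(a\equiv b\) modulo~\(m\).
\end{proof}

\section{The Oka principle after a split morphism}\label{s:oka}

We prove Theorem~\ref{main-oka} in Section~\ref{ss:induction}. The essential step is in Section~\ref{ss:bump}.

\subsection{Extension across a bump}\label{ss:bump}

By a \emph{bump}, we mean a Cartan pair \((K_1,K_2)\) in~\(\CC^N\), in the sense of~\cite[Section~5.7]{For}, such that \(K_{12}=K_1\cap K_2\) is nonempty and convex in a holomorphic chart defined on a Euclidean ball. Since balls are Runge, \(K_{12}\) is then polynomially convex. We use the gluing theorem for sprays~\cite[Proposition~5.9.2]{For}:

\begin{theorem}[Forstnerič]\label{gluing}
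Let \((K_1,K_2)\) be a Cartan pair, \(\BB\) a closed ball in a complex vector space, and \(G\) a holomorphic map from \(K_1\times\BB\) to a complex manifold. Suppose that its derivative in the second variable is surjective along \(K_{12}\times\{0\}\). If \(G\) is a uniform limit, on a neighborhood of \(K_{12}\times\BB\), of maps holomorphic on \(K_2\times\BB\), then \(G(-,0)\) is a uniform limit, near~\(K_1\), of maps holomorphic on \(K_1\cup K_2\).
\end{theorem}

\begin{proposition}\label{bump}
Let \((K_1,K_2)\) be a bump, \(V\) a smooth affine variety, and \(f\colon K_1\to V\) holomorphic. There are a split morphism \(\iota\colon V\to V'\) and a holomorphic map \(K_1\cup K_2\to V'\) whose restriction to~\(K_1\) is holomorphically homotopic to~\(\iota f\).
\end{proposition}

\begin{proof}
By Example~\ref{parallel}, we may assume \(V=M\). Choose \(x_0\in K_{12}\) and put \(b=f(x_0)\). Contracting~\(K_{12}\) linearly to~\(x_0\) in its chart gives a holomorphic homotopy \(\phi\colon K_{12}\times[0,1]\to M\) from~\(f\) to the constant map~\(b\). We apply Lemma~\ref{branch} to~\(\phi\) and set
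\[
k=2\nu+2,\qquad k'=2\nu+2k\delta+2.
\]

\emph{Step 1: the variety \(V'\).}
Let \(P\) be the affine space of pairs \((\tau,\sigma)\), where \(\tau\in T\) and \(\sigma\) is monic of degree~\(k'\). Let \(V'\) parametrize triples \((\tau,\sigma,D)\), where \(D\) is an open and closed subscheme of~\(Z(\sigma)\). This is the scheme of idempotents of a finite free algebra over~\(P\), so it is affine and étale over~\(P\). The universal triple defines \(r=[D,\sigma]\in\Fr(V',M)\).

\emph{Step 2: the morphism \(\iota\).}
We work over \(M\times\Af^N\) with the family \((a,x)\mapsto\tau_{a,b,x}\). Put \(p=(t-1)(t-\tfrac12)^{k-1}\), and write
\[
Z(p)=\Gamma_b\sqcup D^\flat,\qquad D=\Gamma_a\sqcup D^\flat.
\]
Then \(D\) is a relative Cartier divisor of degree~\(k\delta\), with equation~\(t\) along~\(\Gamma_a\) and~\(p\) along~\(D^\flat\). The base is affine, so Lemma~\ref{interpolation} gives a monic~\(\sigma\) of degree~\(k'\) that agrees with these equations on the double~\(2D\). By Nakayama's lemma, \(D\) is open and closed in~\(Z(\sigma)\). This defines \(\tilde\iota\colon M\times\Af^N\to V'\). Let \(\iota\) be its restriction to \(M\times\{0\}\).

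By Lemma~\ref{rules}, we have \(r\iota=\id+[D^\flat,p]\). The class \([\Gamma_b,p]\) is constant, since it is pulled back from the affine space of those~\(\tau\) that satisfy Lemma~\ref{branch}\,(i) at \((b,1)\). The class \([Z(p),p]\) is constant, since it is pulled back from~\(T\). Thus
\[
(r+[\Gamma_b,p])\iota=\id+[Z(p),p]
\]
shows that \(\iota\) is split.

\emph{Step 3: an entire map to \(V'\).}
Let \(\cB\) be the space of tuples \((\tau,h,s,w,\sigma)\) consisting of
\begin{itemize}
\item a point \((\tau,h)\in T\times H\);
\item a Baker--Akhiezer function~\(s\) of exponent~\(h\) and degree~\(k\);
\item an element \(w\in\cA_\tau/(s)\);
\item a monic~\(\sigma\) of degree~\(k'\) with \(\sigma\equiv\exp(w)s\) modulo~\(s^2\).
\end{itemize}
By Lemma~\ref{interpolation} and the choice of \(k\) and~\(k'\), this is a tower of holomorphic affine bundles over \(T\times H\). Such bundles over a Euclidean space are trivial, so \(\cB\) is biholomorphic to a Euclidean space. The last condition implies that \(Z(s)\) is open and closed in~\(Z(\sigma)\). Hence \((\tau,\sigma,Z(s))\) defines a holomorphic map \(\cB\to V'\).

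\emph{Step 4: lifting a spray.}
Put \(G_0(x)=\tilde\iota(f(x),x)\) for \(x\) near~\(K_1\). Scaling the second argument gives a holomorphic homotopy from~\(G_0\) to~\(\iota f\). Since \(V'\to P\) is étale, translation in~\(P\) by vectors~\(\zeta\) in a small ball~\(\BB\) extends~\(G_0\) to a map \(G\colon K_1\times\BB\to V'\) that is a local isomorphism in~\(\zeta\). We write \(G(x,\zeta)=(\tau_\zeta,\sigma_\zeta,D_\zeta)\), omitting~\(x\). We claim that the restriction of~\(G\) to \(K_{12}\times\BB\) lifts to~\(\cB\) after shrinking~\(\BB\).

First let \(\zeta=0\). For \(x\) near~\(K_{12}\), the branch is available. Choose a polynomial~\(q(t)\) such that \(p^\sharp=t(t-\tfrac12)^{k-1}\exp(q)\) satisfies
\[
p^\sharp\equiv t\pmod{t^2},\qquad p^\sharp\equiv p\pmod{(t-\tfrac12)^{2k-2}}.
\]
Let \(s_0\) be the function over~\(\Delta\) that equals~\(p^\sharp\) on the branch and~\(p\) on its complement. Both \(p^\sharp\) and~\(p\) have winding number~\(k\) along~\(\partial\Delta\), so \(s_0\) is of type~\(k\). By construction, \(s_0=\sigma_0\) on~\(2D_0\).

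For small~\(\zeta\), the divisor~\(D_\zeta\) lies over the interior of~\(\Delta\). We regard~\(s_0\) as a section of~\(\cA_{\tau_\zeta}\) through its coordinates in the basis~\(e_\alpha\). Consider the function on \(Z(\sigma_\zeta^2)\) that equals \(\sigma_\zeta-s_0\) on~\(2D_\zeta\) and vanishes on the rest. Let \(\eta_\zeta\) be its representative in the span of the~\(t^je_\alpha\) with \(0\leq j<2k'\). It is holomorphic in \((x,\zeta)\), and \(\eta_0=0\).

Therefore, \(s_\zeta=s_0+\eta_\zeta\) agrees with~\(\sigma_\zeta\) on~\(2D_\zeta\). It is still of type~\(k\) for small~\(\zeta\), because a section close to~\(1\) has a logarithm. Lemma~\ref{factor} gives \(s_\zeta=\exp(\xi_+)s\), where \(s\) is a Baker--Akhiezer function of degree~\(k\) and some exponent~\(h\). The scheme~\(Z(s)\) contains~\(D_\zeta\), and both have length~\(k\delta\), so they are equal. The tuple
\[
(\tau_\zeta,\ h,\ s,\ \xi_+|_{D_\zeta},\ \sigma_\zeta)\in\cB
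\]
is the desired lift.

\emph{Step 5: gluing.}
The set \(K_{12}\times\BB\) is polynomially convex, and \(\cB\) is a Euclidean space. By Oka--Weil, we can approximate the lift on a neighborhood by polynomial maps. Hence \(G\) is approximated there by entire maps to~\(V'\). Theorem~\ref{gluing} gives a holomorphic map on \(K_1\cup K_2\) that is close to~\(G_0\) near~\(K_1\), and thus holomorphically homotopic to~\(\iota f\) there.
\end{proof}

\subsection{The induction}\label{ss:induction}

We follow the scheme of~\cite[Sections~5.10 and~5.11]{For}, with Proposition~\ref{bump} in place of the convex approximation property. The only difference is that the target changes at each step. We prove a relative statement:

\begin{theorem}\label{relative}Let \(K\subset X\subset\CC^N\) be polynomially convex compact sets and \(V\) a smooth affine variety. Let \(f\) be a continuous map from a neighborhood of~\(X\) to~\(V\) that is holomorphic near~\(K\). Then there is a split morphism \(\iota\colon V\to V'\) such that \(\iota f\) is homotopic to a map holomorphic near~\(X\), through maps holomorphic on a fixed neighborhood of~\(K\).
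\end{theorem}

\begin{pro}\end{pro}
\begin{proof}
Choose a Stein neighborhood~\(\Omega\) of~\(X\) on which \(f\) is defined. Choose a strongly plurisubharmonic Morse exhaustion~\(\rho\) of~\(\Omega\) such that \(\rho<0\) on~\(K\), the value~\(0\) is regular, and \(f\) is holomorphic near \(\{\rho\leq0\}\). We may assume that the critical points lie on distinct levels and are in the normal form of~\cite[Section~3.10]{For}.

Call a compact set \(L\supset\{\rho\leq0\}\) \emph{good} if there are a split morphism \(\iota\colon V\to V'\) and a continuous map \(g\colon\Omega\to V'\) that is holomorphic near~\(L\) and homotopic to~\(\iota f\) through maps holomorphic on a fixed neighborhood of~\(K\). The set \(\{\rho\leq0\}\) is good. It suffices to prove that all higher sublevel sets are good.

\emph{The noncritical case.}
Let \(L\subset L'\) be compact sublevel sets of a strongly plurisubharmonic function without critical values in between. Suppose that \(L\) is good, witnessed by~\(g\). By~\cite[Lemma~5.10.3]{For}, \(L'\) is obtained from~\(L\) by attaching finitely many convex bumps. The construction makes them convex in finitely many small coordinate charts, which we take to be defined on Euclidean balls. They are thus bumps in our sense.

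Repeated application of Proposition~\ref{bump} gives a split morphism~\(\iota'\) and a map~\(g'\), holomorphic near~\(L'\), that is holomorphically homotopic to~\(\iota'g\) near~\(L\). Since \(L\) is a deformation retract of~\(L'\), we can extend this to a homotopy between \(g'\) and~\(\iota'g\) near~\(L'\). Cutting it off outside a neighborhood of~\(L'\) shows that \(L'\) is good.

\emph{The critical case.}
Let \(c\) be a critical value, and suppose that \(L=\{\rho\leq c-\epsilon\}\) is good for a small \(\epsilon>0\). Let \(D\) be the totally real disk through the critical point that is attached to~\(L\). By Mergelyan approximation for maps to manifolds~\cite[Theorem~3.8.1]{For}, \(g\) is approximated on \(L\cup D\) by a map holomorphic near this set. Hence a compact neighborhood of \(L\cup D\) is good, with the same target.

By~\cite[Lemma~3.11.1]{For}, there is a strongly plurisubharmonic function with two sublevel sets and no critical values between them, such that the first contains \(L\cup D\) and lies in this neighborhood, while the second contains \(\{\rho\leq c+\epsilon'\}\) for some \(\epsilon'>0\). The noncritical case shows that the latter set is good.

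Each sublevel set of~\(\rho\) is reached after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-oka}]
We may assume that \(K\subset\CC^N\) is polynomially convex. For~(i), extend~\(f\) to a neighborhood and apply Theorem~\ref{relative} to \(\emptyset\subset K\).

For~(ii), extend a homotopy from~\(g_0\) to~\(g_1\) to a neighborhood of \(K\times[0,1]\subset\CC^{N+1}\), so that it is independent of the last variable near \(0\) and~\(1\). Apply Theorem~\ref{relative} to \(K\times\{0,1\}\subset K\times[0,1]\). We obtain a holomorphic map \(K\times[0,1]\to V'\) whose ends are holomorphically homotopic to \(\iota g_0\) and~\(\iota g_1\).
\end{proof}

\section{The comparison theorem}\label{s:comparison}

We treat Stein compacta in Section~\ref{ss:stein} and prove Theorem~\ref{main} in Section~\ref{ss:banach}.

\subsection{Stein compacta}\label{ss:stein}

Fix a Stein compactum~\(K\). We call a stable presheaf \emph{torsion} if its values are torsion groups.

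\begin{lemma}\label{homotopic}
For a torsion stable presheaf~\(F\), homotopic holomorphic maps \(g_0\), \(g_1\colon K\to V\) induce the same map \(F(V)\to F(\sO(K))\).
\end{lemma}

\begin{proof}
Take~\(\iota\) as in Theorem~\ref{main-oka}\,(ii). By Theorem~\ref{main-rig}, \(\iota g_0-\iota g_1\) is divisible by every positive integer, so it annihilates torsion classes. We conclude since \(\iota^*\) is surjective.
\end{proof}

\begin{lemma}\label{kernel}
Let \(F\) be a torsion stable presheaf, \(j\colon V\to V'\) a morphism of smooth affine varieties, and \(f\colon K\to V\) a continuous map. Suppose that \(jf\) is homotopic to a holomorphic map~\(g\). If \(\gamma\in F(V')\) satisfies \(j^*\gamma=0\), then \(g^*\gamma=0\).
\end{lemma}

\begin{proof}
By Theorem~\ref{main-oka}\,(i), there are a split morphism \(\iota\colon V\to W\), say with \(r\iota=\id+c\), and a holomorphic map~\(g'\) homotopic to~\(\iota f\). The correspondences
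\[
jr\in\Fr(W,V'),\qquad\id+jc\in\Fr(V',V')
\]
agree when restricted to~\(V\). Lemma~\ref{amalgam} gives \(z\in\Fr(U,V')\) and morphisms \(q_0\colon W\to U\) and \(q_1\colon V'\to U\). The holomorphic maps \(q_0g'\) and \(q_1g\) are homotopic, so they pull \(z^*\gamma\) back to the same class by Lemma~\ref{homotopic}. The first pullback is \(g'^*r^*j^*\gamma=0\). The second is \(g^*\gamma+c^*j^*\gamma=g^*\gamma\).
\end{proof}

\begin{theorem}\label{stein}
For every stable presheaf~\(F\), the canonical map \(F(\sO(K))\to F^{\tp}(K)\) is surjective. If \(F\) is torsion, it is bijective.
\end{theorem}

\begin{proof}
Consider a continuous map \(f\colon K\to V\) and \(\beta\in F(V)\). By a \emph{realization} of \((f,\beta)\), we mean a morphism \(j\colon V\to V'\), a holomorphic map~\(g\) homotopic to~\(jf\), and a class \(\gamma\in F(V')\) with \(j^*\gamma=\beta\). One exists by Theorem~\ref{main-oka}\,(i). The class \(g^*\gamma\) maps to the class of \((f,\beta)\), which proves surjectivity.

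Now let \(F\) be torsion. Given two realizations, we apply Lemma~\ref{kernel} to the product of their targets and the difference of their classes. This shows that \(f^!\beta=g^*\gamma\) is independent of the realization, and it is additive in~\(\beta\).

For \(u\colon V\to V''\) and \(\beta''\in F(V'')\), a realization of \((uf,\beta'')\) gives one of \((f,u^*\beta'')\). Hence the maps~\(f^!\) define a homomorphism \(F^{\tp}(K)\to F(\sO(K))\). It is a left inverse to the canonical map, because we can take \(j=\id\) when \(f\) is holomorphic.
\end{proof}

\subsection{Banach algebras}\label{ss:banach}

Let \(A\) be a Banach algebra and \(X=\Sp(A)\). We resolve~\(A\) by rings of holomorphic germs.

Let \(S\) be a set with a map to~\(A\). For a finite tuple~\(b\) in~\(S\), let \(K_b\subset\CC^b\) be the polynomial hull of the image of~\(X\). We put
\[
\mathsf R(S)=\injlim_b\sO(K_b).
\]
This is a filtered colimit of smooth algebras, and the holomorphic functional calculus gives a homomorphism \(\mathsf R(S)\to A\).

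By Oka--Weil, a tuple~\(b\) of germs along~\(K_{b'}\) maps \(K_{b'}\) into~\(K_b\). Composition of germs therefore makes~\(\mathsf R\) a monad on sets over~\(A\), and \(A\) is an algebra over it. Let \(R_\bullet=\mathsf R^{\bullet+1}(A)\to A\) be the bar resolution. It is a simplicial \(\CC\)-algebra, functorial in~\(A\).

\begin{lemma}\label{resolution}
For every smooth affine variety~\(V\), the map \(V(R_\bullet)\to V(A)\) is a trivial Kan fibration.
\end{lemma}

\begin{proof}
The map \(R_\bullet\to A\) is a surjection of simplicial abelian groups and has an extra degeneracy as a map of simplicial sets. It is thus a trivial Kan fibration.

Embed \(V\) in~\(\Af^N\), and choose a holomorphic retraction~\(\pi\) from a neighborhood onto~\(V\). If \(z\in R_n^N\) lies over a point of \(V(A)\), then \(K_z\subset V\), so the functional calculus defines \(\pi(z)\in V(R_n)\). By Cartan's Theorem~B, the entries of \(\pi-\id\) lie in the ideal of~\(V\) in \(\sO(K_z)\). Hence \(\pi(z)\) and~\(z\) have the same image in \(V(A)\), and \(\pi(z)=z\) if \(z\in V(R_n)\). This exhibits \(V(R_\bullet)\) as a retract of \(R_\bullet^N\times_{A^N}V(A)\) over \(V(A)\).
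\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The spectrum \(E^{\lis}(B)\) is the coend of~\(E\) with the functor \(V\mapsto V(B)\). Hence Lemma~\ref{resolution} gives
\[
E^{\lis}(A)/m\simeq\lvert E^{\lis}(R_\bullet)/m\rvert.
\]
The stable presheaf \(F_i(V)=\pi_i(E(V)/m)\) is killed by~\(m^2\). Write \(R_n=\mathsf R(S)\). Since \(S\to A\) is surjective, \(X\) is the cofiltered limit of the~\(K_b\). Since a smooth variety is an absolute neighborhood retract, homotopy classes of maps into it take this limit to a colimit. By Theorem~\ref{stein},
\[
\pi_i(E^{\lis}(R_n)/m)\simeq\injlim_bF_i(\sO(K_b))\simeq\injlim_bF_i^{\tp}(K_b)\simeq F_i^{\tp}(X).
\]
This composite is induced by \(R_n\to\sC(X)\), so it is compatible with the simplicial structure maps. The simplicial spectrum is therefore constant, and \(\pi_i(E^{\lis}(A)/m)\simeq F_i^{\tp}(X)\) naturally in~\(A\). The Gelfand transform induces the identity of~\(X\), so it induces an equivalence.
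\end{proof}

\begin{remark}
In~\cite{Aok}, the Kan extension is taken from smooth \(\QQ\)-algebras. The resolution~\(R_\bullet\) also computes that extension, so Theorem~\ref{main} applies to the complexes \(\ZZ(q)^{\lis}\) defined there.
\end{remark}

\section{Remarks on cycles and coniveau}\label{s:cycles}

We first spell out Corollary~\ref{list}.

\begin{example}
Motivic cohomology with finite coefficients is a torsion stable presheaf, and it remains so after replacing \(V\) by \(Y\times V\). The groups \(H^i_{\textnormal{Zar}}(V;\mathcal H^j(\ZZ/m))\) of~\cite{BO} are represented in \(\SH(\CC)\) by homotopy modules. Witt groups are represented as well, and they are killed by~\(2\) over~\(\CC\). All of these commute with filtered colimits of regular \(\CC\)-algebras, so Theorem~\ref{stein} applies.
\end{example}

For a semianalytic Stein compactum, Benoist~\cite{Ben} identified \(H^*(K;\ZZ/m)\) with the étale cohomology of \(\Spec\sO(K)\). The coniveau filtration on the latter has a description that does not refer to the complex structure of~\(K\):

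\begin{corollary}
Let \(K\) be a semianalytic Stein compactum. A class in \(H^i(K;\ZZ/m)\) has coniveau at least~\(c\) if and only if it is the pullback, along a continuous map, of a class of coniveau at least~\(c\) on a smooth affine variety.
\end{corollary}

\begin{proof}
For a regular \(\CC\)-algebra, the classes of coniveau at least~\(c\) form the image of motivic cohomology of degree~\(i\) and weight \(i-c\). This follows from Bloch--Ogus theory~\cite{BO,Pan} and the norm residue theorem~\cite{Voe}. Hence they define a stable presheaf~\(F\) whose value \(F(\sO(K))\) is the corresponding step of the filtration. By Theorem~\ref{stein}, this is the image of \(F^{\tp}(K)\to H^i(K;\ZZ/m)\).
\end{proof}

Finally, forgetting the framings in Theorem~\ref{main-oka} gives a statement in classical terms. Although \(V\) may contain no entire curve, its symmetric powers satisfy the Oka principle in the limit:

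\begin{corollary}
Let \(V\) be a connected smooth quasiprojective variety and \(v_0\in V\). For every continuous map~\(f\) from a Stein compactum~\(K\) to~\(V\), there is \(d\geq1\) such that \(f+(d-1)v_0\colon K\to\Sym^dV\) is homotopic to a holomorphic map.
\end{corollary}

\begin{proof}
By passing to a Jouanolou torsor, we may assume that \(V\) is affine. Take \(\iota\colon V\to V'\) with \(r\iota=\id+c\) and a holomorphic map~\(g\) homotopic to~\(\iota f\). We may assume that \(V'\) is connected. A representative of~\(r\) is finite locally free of some degree~\(d\), so it defines a morphism \(V'\to\Sym^dV\). Its composite with~\(g\) is holomorphic and homotopic to \(f+c\), and the constant cycle~\(c\) can be moved to \((d-1)v_0\).
\end{proof}

\end{document}
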